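# Singular spectrum of the Laplacian on complete manifolds of positive sectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yau conjectured that the Laplacian on a complete noncompact manifold of nonnegative sectional curvature has no eigenvalues. We disprove this in every dimension $n\ge3$. The example is a strictly convex hypersurface with an axial analytic asymptotically cylindrical end and infinitely many embedded eigenvalues. For $n\ge4$ we construct complete metrics of positive sectional curvature on $\mathbb R^n$ with an interval of singular continuous spectrum, and others with eigenvalues dense in an interval. We also show that the absolutely continuous spectrum is $[0,\infty)$ whenever the Ricci curvature is nonnegative and the volume growth is linear or Euclidean. No decay of curvature is assumed.

## 1. Introduction

Let $(\mathcal M,g)$ be a complete connected noncompact Riemannian manifold of dimension $n\ge2$ without boundary, and let $\Delta\ge0$ be its Laplacian on functions. The spectral type of $\Delta$ is most often found by comparing $g$ with a model metric, which it approaches at a prescribed rate; for cylindrical models see e.g. [22]. We are interested in two hypotheses that prescribe no rate.

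The first is analyticity. Kalvin [19] considered asymptotically cylindrical ends on which the metric is analytic in the axial variable. He proved that, however slow the convergence, there is no singular continuous spectrum and eigenvalues accumulate only at thresholds. Examples of accumulation are given in [20].

The second is a sign condition on the curvature. If $\operatorname{Ric}\ge0$, the spectrum of $\Delta$ is $[0,\infty)$ [25], but this says nothing about its type. Yau [26] conjectured that there are no eigenvalues when the sectional curvature is nonnegative. Escobar [13] proved this under an assumption of rotational symmetry. Further criteria for absence of eigenvalues were found by Escobar and Freire [14] and by Donnelly and Garofalo [12]. Donnelly [10] treated nonnegative Ricci curvature with Euclidean volume growth and quadratic curvature decay; see also the survey [11]. Manifolds with dense embedded eigenvalues are known when no sign is imposed on the curvature [18]. We know of no earlier counterexample to Yau's conjecture.

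We show that the conjecture fails for all $n\ge3$, already within Kalvin's class. For $n\ge4$, positive curvature does not even imply the conclusions that analyticity gives: singular continuous spectrum and dense point spectrum both occur. On the other hand, nonnegative Ricci curvature forces absolutely continuous spectrum at both extremes of volume growth.

The proof has three ingredients.

(i) For closed convex hypersurfaces of dimension at least two with a reflection symmetry, the lowest odd eigenvalue can *increase* as the hypersurface expands. A convex tube that widens slowly can therefore confine odd functions. Protecting embedded eigenvalues by a symmetry is a standard device for waveguides and cylindrical ends [15, 7, 20]. What has to be shown is that it is compatible with convexity.

(ii) With two noncompact directions, such confining regions can be created arbitrarily far away by cutting caps off a convex body. A remote region can be tuned to split a given eigenfunction in half, or detuned to leave it almost unchanged. Repeated splitting of eigenvalues was used by Kiselev [21] for one-dimensional Schrödinger operators. Our category argument follows Simon [23]. We also use the von Neumann–Wigner noncrossing principle, in the spirit of [24], and the usual decoupling of distant wells [17].

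(iii) A lower bound on the resolvent at one negative energy implies absolutely continuous spectrum at almost every positive energy. This principle comes from the work of Denisov [8] and Denisov and Kupin [9] on Schrödinger operators; see [1] for its relation to wave propagation. We prove a version for complete manifolds and verify its hypothesis by comparison geometry.

Section 2 fixes the geometric setting, and Section 3 states and discusses the theorem. Section 4 contains the first counterexample. In Section 5 we construct the remote confining regions, which we call wells. Sections 6 and 7 produce singular continuous and dense point spectrum. Section 8 treats the absolutely continuous spectrum and completes the proof.

## 2. Cylindrical ends, convex hypersurfaces and reflections

**Definition 2.1** (cf. [19]). Suppose that, outside a compact set, $\mathcal M$ is $\mathbb R_+\times\Sigma$ with $\Sigma$ closed. The end is *axial analytic asymptotically cylindrical* if the coefficients of $g$ extend holomorphically in $x\in\mathbb R_+$ to a sector $|\arg x|<\alpha$, as functions with values in smooth tensor fields on $\Sigma$, and converge in $C^1(\Sigma)$ to those of a product metric $dx^2+h$, uniformly as $x\to\infty$ in the sector. The eigenvalues of the Laplacian of $(\Sigma,h)$ are called *thresholds*.

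Our examples start from level sets. Let $\Phi$ be smooth with positive definite Hessian on a convex open subset of $\mathbb R^{n+1}$. Assume that $\Phi<1$ somewhere and that $\{\Phi\le1\}$ is unbounded and closed in $\mathbb R^{n+1}$. Then $\{\Phi=1\}$ is a complete connected noncompact hypersurface with positive definite second fundamental form. By the Gauss equation its sectional curvature is positive. It is diffeomorphic to $\mathbb R^n$ by the Gromoll–Meyer theorem [16].

To combine convex functions we use the regularized maximum
$$
\operatorname{mx}_\delta(a,b)=\tfrac12\bigl(a+b+\vartheta(a-b)\bigr),
$$
where $\vartheta$ is smooth, even and convex, and $\vartheta(s)=|s|$ for $|s|\ge\delta$. This function is convex, is at least $\max(a,b)$, and equals $\max(a,b)$ when $|a-b|\ge\delta$. Its partial derivatives are nonnegative and have sum one. Consequently, at each point,
$$
\operatorname{Hess}\operatorname{mx}_\delta(A,B)\ge\theta\operatorname{Hess}A+(1-\theta)\operatorname{Hess}B\quad\text{for some }\theta\in[0,1].\tag{2.1}
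$$

We write $y=(z,y')\in\mathbb R\times\mathbb R^m$. The words *odd* and *invariant* always refer to the reflection $z\mapsto-z$. For an invariant metric $g$, the odd functions reduce the Laplacian. We denote the restriction by $\Delta_g^-$ and its min–max values by $\lambda_1(g)\le\lambda_2(g)\le\cdots$.

We use the standard decomposition principle: if $\|\nabla u\|^2\ge E\|u\|^2$ for all odd $u\in C_c^\infty$ supported outside some compact set, then $\sigma_{ess}(\Delta_g^-)\subset[E,\infty)$.

## 3. Spectral types under nonnegative curvature

**Theorem 3.1.**

1. *For every $n\ge3$ there is a hypersurface in $\mathbb R^{n+1}$, diffeomorphic to $\mathbb R^n$, which is complete, has positive sectional curvature, and has an axial analytic asymptotically cylindrical end, such that its Laplacian has infinitely many eigenvalues accumulating from below at a threshold.*

2. *For every $n\ge4$ there is a smooth complete metric of positive sectional curvature on $\mathbb R^n$ for which $\sigma_{sc}(\Delta)$ contains an interval.*

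3. *For every $n\ge4$ there is a smooth complete metric of positive sectional curvature on $\mathbb R^n$ for which the eigenvalues of $\Delta$ are dense in an interval.*

4. *Let $(\mathcal M,g)$ be complete and noncompact with $\operatorname{Ric}\ge0$, and let $o\in\mathcal M$. Suppose that either $\operatorname{vol}B(o,r)\le Cr$ for all $r\ge1$, or $\operatorname{vol}B(o,r)\ge cr^n$ for all $r\ge1$, where $c>0$. Then $\sigma_{ac}(\Delta)=[0,\infty)$. More precisely, for some $f\in C_c^\infty(\mathcal M)$ the absolutely continuous part of the spectral measure of $f$ has positive density almost everywhere on $(0,\infty)$.*

Assertion 1 disproves Yau's conjecture for $n\ge3$. By [19], these examples have essential spectrum $[0,\infty)$ and no singular continuous spectrum. Slow convergence is what produces infinitely many eigenvalues. The metric may approach its limit like $x^{-\gamma}$ with any $\gamma\in(0,2)$, or like $1/\log x$.

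If one asks only for nonnegative curvature, the intervals in assertions 2 and 3 can be replaced by half-lines when $n\ge7$. It suffices to take the product with a large cubic flat $3$-torus, since the sums of three squares have bounded gaps.

Assertion 4 covers the slowest and the fastest volume growth compatible with $\operatorname{Ric}\ge0$. The first case includes all asymptotically cylindrical manifolds with $\operatorname{Ric}\ge0$, without analyticity and at any rate of convergence.

We do not settle Yau's conjecture for surfaces, assertions 2 and 3 for $n=3$, or assertion 4 for intermediate volume growth.

## 4. Geometry of the cross-section and accumulation of eigenvalues

In this section we construct the cross-sections and prove assertion 1. Let $m\ge2$ and put
$$
F_0(y)=z^2/4+|y'|^2,\qquad K=\{F_0\le1\}\subset\mathbb R^{m+1},\qquad\Sigma=\partial K .
$$
The lowest odd eigenvalue of an invariant closed strictly convex hypersurface is the first Dirichlet eigenvalue of its half $\{z>0\}$. It is therefore positive, and simple among odd functions. For $\Sigma$ we denote it by $\nu$.

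**Lemma 4.1.** *On an invariant convex neighborhood $U$ of $K$ there is a smooth invariant function $F$ with the following properties.*

1. *$\operatorname{Hess}F>0$, $\{F\le1\}=K$, $\{F=1\}=\Sigma$, and $F$ is real analytic near $\Sigma$.*
2. *The lowest odd eigenvalue $\Lambda(\tau)$ of $\{F=\tau\}$ is smooth near $\tau=1$, and $\Lambda'(1)>0$.*

*Proof.* Put $F_1=(F_0-1)e^{Lz^2}$, where $L>0$ will be chosen below. On $T\Sigma$ we have $\operatorname{Hess}F_1=e^{Lz^2}\operatorname{Hess}F_0>0$. Hence there are $N_0$ and $\delta\in(0,1)$ such that
$$
\operatorname{Hess}F_1+N\,dF_1\otimes dF_1>0\quad\text{on }\{|F_0-1|\le\delta\}\text{ for all }N\ge N_0 .
$$
Thus $e^{NF_1}$ has positive definite Hessian on this collar. Choose $N\ge N_0$ with $e^{-N\delta}<1/8$, and set
$$
F=\operatorname{mx}_{1/8}\bigl((1+F_0)/4,\ e^{NF_1}\bigr),\qquad U=\{F_0<1+\delta\}.
$$
Then $F=(1+F_0)/4$ on $\{F_0\le1-\delta\}$, and $F=e^{NF_1}$ near $\Sigma$. Property 1 follows from (2.1).

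Let $Y(\tau,\omega)$, $\omega\in\Sigma$, be the flow of $\nabla F/|\nabla F|^2$ with $Y(1,\omega)=\omega$. For $\tau$ near $1$ it maps $\Sigma$ equivariantly onto $\{F=\tau\}$. Let $h_\tau$ be the pulled back metric on $\Sigma$, and let $u_\tau$ be its real normalized odd ground state. By simplicity, $\Lambda(\tau)$ and $u_\tau$ depend smoothly on $\tau$.

We have $\partial_\tau h_\tau=2|\nabla F|^{-1}\mathrm{II}$, where $\mathrm{II}>0$ is the second fundamental form. Differentiating the Rayleigh quotient gives
$$
\Lambda'(1)=\frac1N\int_\Sigma\frac{e^{-Lz^2}}{|\nabla F_0|}\,Q,\qquad
Q=(\operatorname{tr}\mathrm{II})\bigl(|\nabla u_1|^2-\nu u_1^2\bigr)-2\,\mathrm{II}(\nabla u_1,\nabla u_1).
$$
The function $Q$ does not depend on $L$ or $N$.

On the equator $\{z=0\}$ we have $u_1=0$, and $\nabla u_1$ is a nonzero multiple of $\partial_z$ by Hopf's lemma. There the principal curvature in the direction $\partial_z$ is $1/4$, and the other $m-1$ principal curvatures equal $1$. Therefore
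$$
Q=(m-5/4)\,|\nabla u_1|^2>0\quad\text{on }\{z=0\}.
$$
A fixed small neighborhood of the equator contributes at least $cL^{-1/2}$ to the integral, while the rest contributes $O(e^{-cL})$. So $\Lambda'(1)>0$ for large $L$. ∎

*Proof of Theorem 3.1, assertion 1.* Take $m=n-1$. Let $W(x)=x^{-\gamma}$ with $0<\gamma<2$, or let $W(x)=1/\log(1+x)$. In both cases $W$ decreases from $\infty$ to $0$ on $(0,\infty)$, and
$$
W''>0,\qquad W'(x)=O(1/x),\qquad x^2W(x)\to\infty\quad(x\to\infty).
$$
By Section 2, the hypersurface
$$
\mathcal M=\{(x,y)\in(0,\infty)\times U:\ W(x)+F(y)=1\}
$$
is complete, positively curved and diffeomorphic to $\mathbb R^n$.

For $x\ge x_0$, with $x_0$ large, parametrize it by $(x,\omega)\mapsto(x,Y(1-W(x),\omega))$. Since $\partial_\tau Y$ is normal to the level sets of $F$,
$$
g=\bigl(1+W'(x)^2\,\partial_\tau Y\cdot\partial_\tau Y\bigr)\,dx^2+h_{1-W(x)}.\tag{4.1}
$$
The map $Y$ is real analytic and $\Sigma$ is compact. Hence $\tau\mapsto Y(\tau,\cdot)$ extends holomorphically to a complex neighborhood of $1$, with values in $C^\infty(\Sigma;\mathbb C^{m+1})$. The functions $W$ and $W'$ are holomorphic in $\operatorname{Re}x>0$ and tend to zero uniformly at infinity. After a shift of $x$, the end therefore satisfies Definition 2.1 with cross-section $(\Sigma,h_1)$.

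For the product metric $dx^2+h_1$, every odd function has Rayleigh quotient at least $\nu$. The metric (4.1) converges to it, so the decomposition principle gives $\sigma_{ess}(\Delta^-_g)\subset[\nu,\infty)$.

Fix a real nonzero $\chi\in C_c^\infty(1,2)$ and put $v_R(x,\omega)=\chi(x/R)\,u_{1-W(x)}(\omega)$. On the support of $v_R$, the coefficient of $dx^2$ in (4.1) is $1+O(R^{-2})$, and $\partial_xv_R=O(R^{-1})$. Hence
$$
\|v_R\|^2=\int\chi(x/R)^2dx+O(R^{-1}),\qquad
\|\nabla v_R\|^2=\int\Lambda(1-W(x))\,\chi(x/R)^2dx+O(R^{-1}).
$$
For large $R$ it follows that
$$
\frac{\|\nabla v_R\|^2}{\|v_R\|^2}\le\nu-\tfrac12\Lambda'(1)\,W(2R)+O(R^{-2})<\nu .
$$
The functions $v_{2^j}$ are odd and have disjoint supports. Thus the spectral subspace of $\Delta_g^-$ for $[0,\nu)$ is infinite dimensional. The spectrum there is discrete, so it consists of infinitely many eigenvalues converging to the threshold $\nu$. They are also eigenvalues of $\Delta$. ∎

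## 5. A background metric and remote wells

In Sections 5–7 we take $n\ge4$ and $m=n-2$, and $x$ ranges over $\mathbb R^2$. In this section we construct a metric with no low odd spectrum. We then deform it, arbitrarily far out, so that low odd spectrum appears.

By Lemma 4.1 we can fix $\tau_*<1$ close to $1$ and numbers
$$
\Lambda(\tau_*)<E_0<E_1<E_2<E_3<E_4<\nu .
$$
The interval in assertions 2 and 3 will be $J=[E_1,E_2]$.

Let $P=\{x_1\ge x_2^2\}$, and let $d_P$ be the signed distance to $\partial P$, negative inside $P$. This function is convex, $1$-Lipschitz and unbounded below. Let $w$ be its convolution with a centered Gaussian probability density. Then
$$
d_P\le w\le d_P+C_0,\qquad|\nabla w|\le1 .
$$
Moreover $\operatorname{Hess}w>0$. Indeed, in each direction there is a line along which $d_P$ is not affine, so the second derivative of $d_P$ in that direction is a nonzero positive measure.

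Fix $\varepsilon>0$ with $\nu(1+\varepsilon^2)^{-1/2}\ge E_4$, and put
$$
W=e^{\varepsilon w},\qquad\Phi(x,y)=W(x)+F_0(y),\qquad\mathcal K=\{\Phi\le1\}\subset P\times K,\qquad\mathcal M=\partial\mathcal K .
$$
By Section 2, $\mathcal M\cong\mathbb R^n$, and the induced metric $\bar g$ is complete with positive sectional curvature. The function $|x|$ is proper on $\mathcal M$.

**Lemma 5.1.** *For every odd $u\in H^1(\mathcal M,\bar g)$ and every Borel set $S\subset\mathbb R^2$,*
$$
\int_{\{x\in S\}}|\nabla u|^2\ge E_4\int_{\{x\in S\}}|u|^2 .
$$

*Proof.* We may assume that $u\in C_c^\infty$. Off the null set $\{y=0\}$, the fiber of $\mathcal M$ over $x$ is $\rho\Sigma$, where $\rho=(1-W(x))^{1/2}\in(0,1)$. Let $ds$ be its surface measure. By the coarea formula the volume element of $\mathcal M$ is $j\,ds\,dx$, where
$$
j=\bigl(1+|\nabla W|^2/|\nabla F_0|^2\bigr)^{1/2}.
$$
On $\mathcal M$ we have $|\nabla W|\le\varepsilon$ and $|\nabla F_0|^2\ge F_0=\rho^2$. Hence $1\le j\le(1+\varepsilon^2)^{1/2}\rho^{-1}$. Keeping only the derivatives along the fiber, we obtain
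$$
\int_{\rho\Sigma}|\nabla u|^2j\,ds\ge\frac{\nu}{\rho^2}\int_{\rho\Sigma}|u|^2ds\ge E_4\int_{\rho\Sigma}|u|^2j\,ds .
$$
Now integrate over $x\in S$. ∎

Put $A_R=\{(x,y)\in\mathcal M:R/2\le|x|\le2R\}$.

**Proposition 5.2.** *Fix $k\ge1$. For every sufficiently large $R$ there is a smooth family $g_{R,t}$, $0\le t\le1$, of invariant metrics of positive sectional curvature on $\mathcal M$ such that:*

1. *$g_{R,0}=\bar g$, $g_{R,t}\le\bar g$, and $g_{R,t}=\bar g$ outside $A_R$;*
2. *there is a $k$-dimensional space of odd functions supported in $A_R$ on which the Rayleigh quotient of $g_{R,1}$ is less than $E_0$.*

*Proof.* Put $G=F+1-\tau_*$. The set $\{G\le1\}$ is compact in the interior of $K$, so we can fix $\delta>0$ such that $F_0\le1-3\delta$ on it. Let $b=\max_KG+\delta+1$.

Let $q=(R,\sqrt R)\in\partial P$, and let $\mathbf n$ be the outward unit normal at $q$. For parameters $D,\eta>0$, which will be independent of $R$, define
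$$
\ell(x)=D+\mathbf n\cdot(x-q)=D-\frac{(x_1-x_2^2)+(x_2-\sqrt R)^2}{\sqrt{1+4R}}\tag{5.1}
$$
and, on $\mathbb R^2\times U$,
$$
\Phi_t=W(x)+\operatorname{mx}_\delta\bigl(F_0(y),\ G(y)+\eta\ell(x)-(1-t)(b+\eta D)\bigr).
$$
Since $\ell$ is affine, (2.1) gives $\operatorname{Hess}\Phi_t>0$. Also $\Phi_t\ge\Phi$, so $\mathcal K_t=\{\Phi_t\le1\}$ is a closed convex subset of $\mathcal K$.

On $P$ we have $\ell\le D$. Hence $\Phi_0=\Phi$ near $\mathcal K$, and $\mathcal K_0=\mathcal K$. For all $t$ we have $\Phi_t=\Phi$ near those points of $\mathcal K$ where $\eta\ell\le-b$. Thus the body changes only over the cap
$$
C_R=\{x\in P:\eta\ell(x)\ge-b\}.
$$
By (5.1), points of $C_R$ satisfy $x_2=\sqrt R+O(R^{1/4})$ and $x_1=R+O(R^{3/4})$. So $C_R\subset\{R/2<|x|<2R\}$ for large $R$. In particular, $\mathcal M_t=\partial\mathcal K_t$ is a hypersurface of the kind described in Section 2.

Every outward normal ray of $\mathcal M_t$ meets $\mathcal M$ exactly once, and transversally. If the ray starts on $\mathcal M$, this holds because the two hypersurfaces are tangent there. If it starts in the interior of $\mathcal K$, it must leave $\mathcal K$, since $\mathcal K\setminus\mathcal K_t$ is bounded, and convexity gives the claim.

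Consequently the nearest point projection $\pi_t:\mathcal M\to\mathcal M_t$ is a diffeomorphism depending smoothly on $t$. It is equivariant and $1$-Lipschitz, and it is the identity where $x\notin C_R$. Let $g_{R,t}$ be the pullback by $\pi_t$ of the induced metric. This proves property 1.

For property 2, choose $r_0$ so large that the $k$th Dirichlet eigenvalue of a planar disk of radius $r_0$ is less than $E_0-\Lambda(\tau_*)$. Let $\mathcal D$ be such a disk, centered at $q-D\mathbf n$. The disk of radius $(R+1/4)^{1/2}$ centered at $(R+1/2,0)$ lies in $P$ and touches $\partial P$ at $q$. Hence $d_P(q-D\mathbf n)=-D$ for $R\ge D^2$. On $\mathcal D$ we therefore have
$$
|\eta\ell|\le\eta r_0,\qquad W\le e^{\varepsilon(C_0+r_0-D)},\qquad|\nabla W|\le\varepsilon W .
$$

For small $\eta$ and large $D$, we have $\mathcal D\subset C_R$, and the map
$$
\mathcal D\times\Sigma\ni(x,\omega)\mapsto\bigl(x,\ Y(\tau_*-\eta\ell(x)-W(x),\omega)\bigr)
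$$
takes values in $\mathcal M_1$. Indeed, on its image $G+\eta\ell=1-W\ge1-\delta$ and $F_0\le1-2\delta$, so the regularized maximum equals its second argument.

As $\eta\to0$ and $D\to\infty$, the metric induced by this equivariant embedding tends to $|dx|^2+h_{\tau_*}$, uniformly for $R\ge D^2$. Fix $\eta$ and $D$ so that it is sufficiently close. The products of $u_{\tau_*}$ with the first $k$ Dirichlet eigenfunctions of $\mathcal D$, transferred to $\mathcal M$, span the required space. ∎

## 6. Families of metrics and singular continuous spectrum

In this section we show that singular continuous spectrum is generic in a space of positively curved metrics.

Consider all smooth invariant complete metrics of positive sectional curvature on $\mathcal M$, with the topology of $C^\infty$ convergence on compact sets. They form a $G_\delta$ subset of a Fréchet space. Indeed, positivity of the metric and of its curvature on a given compact set is an open condition. Completeness means that, for each integer $i$, the complement of some compact set has distance greater than $i$ from a base point; for each $i$ this is again an open condition.

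Let $\mathcal G$ consist of those metrics in this space which equal $\bar g$ outside a compact set, and let $\mathcal X$ be the closure of $\mathcal G$ in this space. Then $\mathcal X$ is completely metrizable.

For $g\in\mathcal X$, multiplication by $(d\mathrm{vol}_g/d\mathrm{vol}_{\bar g})^{1/2}$ transfers $\Delta_g^-$ to a selfadjoint operator $H_g$ in the fixed space $\mathcal H$ of odd functions in $L^2(\mathcal M,\bar g)$. By completeness, the odd functions in $C_c^\infty$ are a common core. Hence $g\mapsto H_g$ is continuous in the strong resolvent sense.

For $g\in\mathcal G$, Lemma 5.1 shows that the spectrum of $H_g$ below $E_4$ is discrete. A smooth family in $\mathcal G$ that varies only on a fixed compact set gives a smooth family of operators with a common domain. In particular, its resolvents are smooth in norm and its min–max values are continuous.

For $g\in\mathcal G$ and large $R$, let $g[R,t]\in\mathcal G$ be the metric equal to $g_{R,t}$ on $A_R$ and to $g$ elsewhere. As $R\to\infty$, we have $g[R,t]\to g$ uniformly in $t$.

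**Lemma 6.1.** *Let $g_t\in\mathcal G$, $0\le t\le1$, be a smooth family that varies only on a fixed compact set. There is a finite dimensional space $\mathcal F$ of real invariant functions in $C_c^\infty$ such that the following holds for almost every sufficiently small $f\in\mathcal F$. For all $t$, the metric $e^{2f}g_t$ belongs to $\mathcal G$, and all eigenvalues of $H_{e^{2f}g_t}$ in $[0,E_3]$ are simple.*

*Proof.* On the real eigenspace of an eigenvalue $\lambda\le E_3$, the first variation under $g\mapsto e^{2f}g$ is the bilinear form
$$
V_f(u,v)=\int f\bigl((n-2)\nabla u\cdot\nabla v-n\lambda uv\bigr)=-\int f\Bigl(\frac{n-2}2\Delta+2\lambda\Bigr)(uv).\tag{6.1}
$$
Here $\lambda>0$, since an odd constant vanishes. We claim that, for orthonormal $u,v$, the functionals
$$
f\mapsto V_f(u,u)-V_f(v,v),\qquad f\mapsto V_f(u,v)\tag{6.2}
$$
are linearly independent on the invariant test functions.

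If not, after rotating the pair $u,v$ we may assume that the second functional vanishes. The function $p=uv$ is invariant, so (6.1) gives $(\Delta+c)p=0$ with $c>0$. By Kato's inequality, $(\Delta+c)|p|\le0$ weakly. Both $p$ and $\nabla p$ are integrable. Testing against cutoffs that increase to $1$ and whose gradients tend uniformly to zero, we obtain $c\int|p|\le0$. Thus $uv\equiv0$, which contradicts unique continuation.

The set of triples $(t,u,v)$, where $u,v$ are real orthonormal eigenfunctions with a common eigenvalue in $[0,E_3]$, is compact. Hence there is one finite dimensional space $\mathcal F$ on which (6.2) are independent for all such triples. By compactness again, the same holds for all metrics $e^{2f}g_t$ with $f$ in a small ball of $\mathcal F$. These metrics lie in $\mathcal G$ if the ball is small enough.

For $i\ge1$ and $N\ge2$, let $Z_{i,N}$ be the set of $(t,f)$ for which $\lambda_i=\dots=\lambda_{i+N-1}\le E_3$ is an eigenvalue of multiplicity exactly $N$. Near a point of $Z_{i,N}$, a smooth real orthonormal frame of the range of the Riesz projection represents the operator by a symmetric $N\times N$ matrix $A(t,f)$. Locally,
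$$
Z_{i,N}\subset\{A_{11}=A_{22},\ A_{12}=0\}.
$$
At the given point, the $f$-derivatives of these two equations are the functionals (6.2). By the implicit function theorem, their solution set has dimension $\dim\mathcal F-1$. Its projection to $\mathcal F$ therefore has measure zero. Countably many such sets cover all the $Z_{i,N}$. ∎

**Lemma 6.2.** *Let $g\in\mathcal G$, and let $\psi$ be a unit eigenvector of $H_g$ with eigenvalue $E\in J$. There are metrics $g_i\in\mathcal G$ converging to $g$ such that every atom of the spectral measure of $\psi$ for $H_{g_i}$ has mass at most $1/2$.*

*Proof.* Let $k$ be the largest index with $\lambda_k(g)=E$, and use Proposition 5.2 with this $k$. Apply Lemma 6.1 to the family $g[R,t]$. We obtain $\hat g_{R,t}=e^{2f_R}g[R,t]$, where $f_R$ may be taken as small as we wish. We choose it so that $\hat g_{R,t}\to g$ uniformly in $t$, and $\lambda_k(\hat g_{R,1})<E_0$.

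There is a fixed $k$-dimensional space of odd test functions on which the Rayleigh quotient of $g$ is less than $E_3$. Hence $\lambda_k(\hat g_{R,t})<E_3$ for all $t$ when $R$ is large. This eigenvalue is simple, so the spectral projection $\Pi_{R,t}$ onto the first $k$ eigenvectors is continuous in $t$.

Since $\lambda_k(g)<\lambda_{k+1}(g)$, we have $\|\Pi_{R,0}\psi\|^2>1/2$ if $f_R$ is small enough. On the other hand, $E_0<E$ and strong resolvent convergence give
$$
\|\Pi_{R,1}\psi\|\le\|\mathbf 1_{[0,E_0]}(H_{\hat g_{R,1}})\psi\|\to0\quad(R\to\infty).
$$
For each large $R$ there is therefore a $t$ with $\|\Pi_{R,t}\psi\|^2=1/2$. Since $\Pi_{R,t}$ is a spectral projection, no atom then has mass greater than $1/2$. ∎

*Proof of Theorem 3.1, assertion 2.* Fix a unit vector $\varphi\in\mathcal H$, and let $\mu_g$ be its spectral measure for $H_g$. It depends weakly continuously on $g\in\mathcal X$. We check that three properties are generic.

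*No atoms in $J$.* For a compact set $C\subset\mathbb R$ put
$$
S_C(g)=\sum_{\lambda\in C}\mu_g(\{\lambda\})^2 .
$$
This is the $\mu_g\otimes\mu_g$-measure of the diagonal of $C\times C$, so it is upper semicontinuous in $g$. We show that for each nonempty open $\mathcal U\subset\mathcal X$, the number $s=\inf_{\mathcal U\cap\mathcal G}S_J$ is zero.

Suppose that $s>0$, and choose $g\in\mathcal U\cap\mathcal G$ with $S_J(g)<s+s^2/2$. Let the largest atom of $\mu_g$ in $J$ be at $E$ and have mass $a$. Then $a\ge S_J(g)\ge s$. Put $\psi=a^{-1/2}\mathbf 1_{\{E\}}(H_g)\varphi$, and take $g_i$ from Lemma 6.2.

Let $I$ be an open interval about $E$ whose closure contains no other point of $\sigma(H_g)$. Then $\mathbf 1_I(H_{g_i})\varphi\to a^{1/2}\psi$. So $\mu_{g_i}(I)\to a$, and each atom of $\mu_{g_i}$ in $I$ has mass at most $a/2+o(1)$. It follows that
$$
\limsup_iS_J(g_i)\le S_{J\setminus I}(g)+a^2/2=S_J(g)-a^2/2<s .
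$$
This is a contradiction. Thus the sets $\{S_J<1/i\}$ are open and dense, and generically $\mu_g$ has no atoms in $J$.

*No absolutely continuous part in $J$.* Consider the metrics for which there is an open set $O\subset\mathbb R$ with $|O|<1/i$ and $\mu_g(J\setminus O)<1/i$. They form an open subset of $\mathcal X$. It contains $\mathcal G$, because for $g\in\mathcal G$ the spectrum in $J$ is finite. On the intersection of these sets over $i$, the restriction of $\mu_g$ to $J$ is singular.

*Spectrum everywhere in $J$.* For an open interval $I\subset J$, the set of $g$ with $\sigma(H_g)\cap I\ne\varnothing$ is open, by strong resolvent continuity. To see that it is dense, take $g\in\mathcal G$ and choose $k$ with $\lambda_k(g)>E_2$. Since $\lambda_k(g[R,1])<E_0$, we have $\lambda_k(g[R,t])\in I$ for some $t$. Here $R$ can be arbitrarily large.

Now let $\varphi$ run through an orthonormal basis, and let $I$ run through the rational intervals in $J$. By Baire's theorem, for a dense $G_\delta$ set of $g\in\mathcal X$ the spectrum of $H_g$ contains $J$ and is purely singular continuous there. Since $H_g$ is unitarily equivalent to a direct summand of $\Delta_g$, we get $J\subset\sigma_{sc}(\Delta_g)$. ∎

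## 7. Persistence of eigenvalues and dense point spectrum

In this section we add wells while keeping them out of resonance with the eigenvalues already created. We use Proposition 5.2 with $k=1$.

**Lemma 7.1.** *The operator $H_{g_{R,t}}$ has at most $CR^n$ eigenvalues in $[0,E_3]$, where $C$ is independent of $R$ and $t$.*

*Proof.* Points of $\mathcal M$ have the form $(x,\rho(x)\omega)$ with $\omega\in\Sigma$. The function $\rho=(1-W)^{1/2}$ is concave and takes values in $[0,1]$. Moving $x$ along a segment with $\omega$ fixed, we see that $\{|x|\le2R\}$ lies in a $\bar g$-ball of radius $2R+C$. The same holds for $g_{R,t}$, since $g_{R,t}\le\bar g$.

The metric $g_{R,t}$ has $\operatorname{Ric}\ge0$. By the Bishop–Gromov inequality, for $r\le1$ this set is covered by at most $C(R/r)^n$ balls of radius $r$, with overlap bounded in terms of $n$. On each ball $B$, Buser's inequality [2] gives
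$$
\int_B|u-u_B|^2\le C_nr^2\int_B|\nabla u|^2,
$$
where $u_B$ is the mean value. If an odd function $u$ has mean zero on all these balls, then this inequality and Lemma 5.1, applied on $\{|x|>2R\}$, yield
$$
\|u\|^2\le(C_n'r^2+E_4^{-1})\|\nabla u\|^2 .
$$
Fix $r$ so that the coefficient is less than $E_3^{-1}$, and apply the min–max principle. ∎

**Lemma 7.2.** *Let $g\in\mathcal G$, and let $e_1,\dots,e_p\in(E_1,E_2)$ be simple eigenvalues of $H_g$ with real unit eigenvectors $\psi_i$. Let $I\subset J$ be an open interval, let $\mathcal U$ be an open neighborhood of $g$, and let $\epsilon>0$. There is $\tilde g\in\mathcal U\cap\mathcal G$ such that $H_{\tilde g}$ has a simple eigenvalue in $I$, and has simple eigenvalues $\tilde e_i$ with real unit eigenvectors $\tilde\psi_i$ satisfying*
$$
|\tilde e_i-e_i|+\|\tilde\psi_i-\psi_i\|<\epsilon .
$$

*Proof.* As invariant cutoffs $\chi\in C_c^\infty$ increase to $1$, the first variation (6.1) of $e_i$ in the direction $\chi$ tends to $-2e_i$. Fix $\chi$ for which all these variations are negative, and put $g^s=e^{2s\chi}g$. There is $s_0>0$ such that, for $0\le s\le s_0$, we have $g^s\in\mathcal U\cap\mathcal G$, the eigenpairs $(e_i(s),\psi_i(s))$ remain simple and within $\epsilon/2$ of the original ones, $e_i(s)\in J$, and $e_i'(s)\le-c<0$.

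We have $\lambda_1(\bar g)\ge E_4$ and $\lambda_1(g_{R,1})<E_0$. Choose $t_R$ such that $\lambda_1(g_{R,t_R})$ is the midpoint of $I$. By Lemma 7.1, for large $R$ there is $s_R\in[0,s_0]$ with
$$
\operatorname{dist}\bigl(e_i(s_R),\sigma(H_{g_{R,t_R}})\bigr)\ge R^{-n-1}\quad\text{for all }i,\tag{7.1}
$$
because the excluded values of $s$ have measure $O(R^{-1})$. Write
$$
g^{in}=g^{s_R},\qquad g^{out}=g_{R,t_R},\qquad\tilde g=g^{s_R}[R,t_R].
$$
For large $R$ we have $\tilde g\in\mathcal U$. All three metrics equal $\bar g$ on $\{R_0<|x|<R/2\}$, with $R_0$ independent of $R$.

Let $u$ be a real normalized odd eigenfunction of any of these metrics, with eigenvalue $\lambda\le E_3$. Put $\phi=\sinh(ad)$, where $d$ is the distance from $|x|$ to $\mathbb R\setminus(R_0,R/2)$ and $a=((E_4-E_3)/2)^{1/2}$. Lemma 5.1 and the eigenvalue equation give
$$
2a^2\|\phi u\|^2\le\|\nabla(\phi u)\|^2-\lambda\|\phi u\|^2=\|u\nabla\phi\|^2\le a^2(1+\|\phi u\|^2).
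$$
Thus $\|\phi u\|$ and $\|\phi\nabla u\|$ are bounded independently of $R$. In particular, the $H^1$ norm of $u$ on $\{R/5\le|x|\le R/4\}$ is $O(e^{-cR})$.

Let $\zeta$ be a cutoff depending on $|x|$, with bounded gradient, equal to $1$ for $|x|\le R/5$ and to $0$ for $|x|\ge R/4$. Let $v$ be $\zeta u$ or $(1-\zeta)u$. Let $H$ be the operator of any metric in $\mathcal G$ that agrees with the metric of $u$ near $\operatorname{supp}v$. The last estimate gives
$$
\|(H+1)^{-1/2}(H-\lambda)v\|=O(e^{-cR}),
$$
and hence
$$
\|\mathbf 1_{\{|H-\lambda|\ge\kappa\}}\,v\|\le C\kappa^{-1}e^{-cR},\qquad0<\kappa\le1.\tag{7.2}
$$

Applying (7.2) to $\zeta\psi_i(s_R)$ and $H_{\tilde g}$, we find an eigenvalue $\tilde e_i=e_i(s_R)+O(e^{-cR})$ of $H_{\tilde g}$. Let $u$ be any real normalized eigenfunction for it. By (7.1) and (7.2) for $g^{out}$, we have $\|(1-\zeta)u\|\to0$. By (7.2) for $g^{in}$, the distance from $\zeta u$ to the line spanned by $\psi_i(s_R)$ tends to zero. Therefore $\tilde e_i$ is simple for large $R$, and its eigenvector is $\psi_i(s_R)+o(1)$ for a suitable choice of sign.

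Next let $u$ be the odd ground state of $g^{out}$. Since $H_{\bar g}\ge E_4$, estimate (7.2) for $\bar g$ gives $\|\zeta u\|\to0$. Applying (7.2) to $(1-\zeta)u$ and $H_{\tilde g}$ then produces an eigenvalue in $I$. Finally, Lemma 6.1 for a constant family makes this eigenvalue simple by an arbitrarily small perturbation, which preserves the other conclusions. ∎

*Proof of Theorem 3.1, assertion 3.* Enumerate the rational open intervals in $J$ as $I_1,I_2,\dots$, and fix a complete distance on $\mathcal X$. Starting from $\bar g$, apply Lemma 7.2 repeatedly. At step $p$ we create a simple eigenvalue in $I_p$. We move the metric and each earlier eigenpair by less than $2^{-p}$, and keep each earlier eigenvalue in its own interval.

The metrics converge to some $g\in\mathcal X$. The $p$th eigenpair converges to a pair $(e_p,\psi_p)$ with $e_p\in\overline{I_p}$ and $\|\psi_p\|=1$. Passing to the limit against odd test functions, which form a core, gives $H_g\psi_p=e_p\psi_p$. The numbers $e_p$ are dense in $J$. ∎

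## 8. Resolvent lower bounds and absolutely continuous spectrum

In this section we prove assertion 4. Let $(\mathcal M,g)$ be any complete manifold, and write $B_r=B(o,r)$. Fix a nonnegative $f\in C_c^\infty(B_1)$ with $\int f=1$, and put
$$
u=(\Delta+1)^{-1}f>0,\qquad\gamma=\limsup_{T\to\infty}e^T\|u\|_{L^2(\mathcal M\setminus B_T)} .
$$

**Lemma 8.1.** *If $\gamma>0$, then the absolutely continuous part of the spectral measure of $f$ has positive density almost everywhere on $(0,\infty)$.*

*Proof.* Let $\mu$ be the even measure on $\mathbb R$ such that $\|\phi(\sqrt\Delta)f\|=\|\phi\|_{L^2(\mu)}$ for even $\phi$. Consider a finite sum $h(k)=\sum c_je^{iks_j}$ with $s_j\ge0$ and $h(i)\ne0$. For large $T$ define
$$
N_T(k)=e^{-ikT}h(k)+e^{ikT}h(-k),\qquad\phi_T(k)=\frac{1-N_T(k)/N_T(i)}{1+k^2}.
$$
The function $\phi_T$ is even, entire of exponential type at most $T$, and $O(k^{-2})$ on $\mathbb R$. By the Paley–Wiener theorem and finite propagation speed [4], $\phi_T(\sqrt\Delta)f$ is supported in $B_{T+1}$. Therefore
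$$
\|u\|_{L^2(\mathcal M\setminus B_{T+1})}\le\|u-\phi_T(\sqrt\Delta)f\|\le\frac{2\|h\|_{L^2(\mu)}}{|N_T(i)|}.
$$
Since $e^{-T}N_T(i)\to h(i)$, we obtain $\gamma\,|h(i)|\le2e\|h\|_{L^2(\mu)}$.

Thus $h\mapsto h(i)$ is bounded in $L^2(\mu)$, and $h(i)=\int hq\,d\mu$ for some $q\in L^2(\mu)$. By the Poisson formula, the finite measure $q\,d\mu-\pi^{-1}(1+k^2)^{-1}dk$ annihilates $e^{iks}$ for all $s\ge0$. By the F. and M. Riesz theorem it equals $G(k)\,dk$, with $G$ in the Hardy space $H^1$ of the upper half-plane.

Let $\mu'$ be the density of the absolutely continuous part of $\mu$. Almost everywhere,
$$
\frac{k-i}{k+i}\,q(k)\mu'(k)=\frac{k-i}{k+i}\,G(k)+\frac1{\pi(k+i)^2}.
$$
The right side belongs to the Hardy space and does not vanish at $k=i$. Its boundary values are therefore nonzero almost everywhere. Hence $\mu'>0$ almost everywhere. ∎

*Proof of Theorem 3.1, assertion 4.* By Lemma 8.1 it suffices to show that $\gamma>0$. Put $v_j=\operatorname{vol}(B_{j+1}\setminus B_j)$.

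*Euclidean growth.* By the Cheeger–Yau comparison theorem [5], the heat kernel is at least $(4\pi t)^{-n/2}e^{-d^2/4t}$ at distance $d$. Integrating against $e^{-t}dt$ and $f$, we get
$$
u\ge c\,r^{-(n-1)/2}e^{-r}\quad\text{at distance }r\ge2\text{ from }o.
$$
The volume assumption implies that $v_j\ge cj^{n-1}$ for infinitely many $j$. Integrating $u^2$ over these annuli gives $\gamma>0$.

*Linear growth.* Take a ray $\beta$ issuing from $o$, and let $b=\lim_{t\to\infty}(t-d(\cdot,\beta(t)))$ be its Busemann function. Then $|b|\le d(o,\cdot)$, and $|\nabla b|=1$ almost everywhere. By Cheeger and Gromoll [3], $b$ is subharmonic, which in our sign convention means that $\Delta b\le0$ weakly.

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put $\theta=\frac12e^{-|\cdot|}*\chi$. Then $\theta$ and $\theta'$ are bounded and nonnegative, $\theta-\theta''=\chi$, and $\theta(s)=ce^s$ for $s\le0$, with $c>0$. The chain rule gives, in the weak sense,
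$$
(\Delta+1)\,\theta(b-T)\le\chi(b-T).
$$

Let $\zeta_r$ be a cutoff equal to $1$ on $B_r$ and supported in $B_{2r}$, with $0\le\zeta_r\le1$ and $|\nabla\zeta_r|\le2/r$. Test this inequality with $\zeta_ru$, and test the equation for $u$ with $\zeta_r\theta(b-T)$. The terms containing $\nabla\zeta_r$ are bounded by
$$
Cr^{-1}(\operatorname{vol}B_{2r})^{1/2}(\|u\|+\|\nabla u\|),
$$
which tends to zero as $r\to\infty$. For $T\ge1$ we obtain
$$
c\,e^{-T}\le\int f\,\theta(b-T)\le\int u\,\chi(b-T)\le\int_{\mathcal M\setminus B_T}u .\tag{8.1}
$$

Put $\gamma_N=\sup_{T\ge N}e^T\|u\|_{L^2(\mathcal M\setminus B_T)}$. For integers $T\ge N$, inequality (8.1) and the Cauchy–Schwarz inequality on each annulus give
$$
c\le\gamma_N\sum_{j\ge0}e^{-j}v_{T+j}^{1/2}.
$$
Average this over $N\le T<2N$. By linear volume growth,
$$
\frac1N\sum_{T=N}^{2N-1}v_{T+j}^{1/2}\le\Bigl(\frac{\operatorname{vol}B_{2N+j}}N\Bigr)^{1/2}\le C(2+j)^{1/2}.
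$$
Hence $\gamma_N$ has a positive lower bound independent of $N$, and $\gamma>0$. This completes the proof of Theorem 3.1. ∎
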